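\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ku}{{\Bbbk}}
\newcommand{\ot}{\otimes}
\newcommand{\nic}{{\mathfrak B}}
\newcommand{\Nn}{{\mathfrak N}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ca}{{\mathcal C}}
\newcommand{\Mo}{{\mathcal M}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\kF}{\ku_\psi F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}

\begin{document}

\title[Module categories over infinite-dimensional Hopf algebras]
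{Module categories over infinite-dimensional pointed Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study exact module categories over the comodules of a bosonized
Nichols algebra of diagonal type with finite root system, without
assuming that the dimension is finite. We show that each of them is
obtained by reflections from a semisimple one. As an application we
give a complete and irredundant list for the quantum groups $U_q(\g)$,
where $\g$ is any semisimple Lie algebra and $q$ is not a root of unity.
\end{abstract}

\maketitle

\section{Introduction}

Module categories play for a tensor category the role that modules play
for a ring. In the absence of semisimplicity, the well-behaved ones are
the \emph{exact} module categories of Etingof and Ostrik \cite{EO}. For
a finite-dimensional Hopf algebra $H$, Andruskiewitsch and Mombelli
\cite{AM} turned their classification into a problem about algebras:
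find all right $H$-simple left $H$-comodule algebras with trivial
coinvariants, up to equivariant Morita equivalence.

\medbreak

Mombelli \cite{M1} solved this problem for the small quantum group
$u_q(\mathfrak{sl}_2)$ and for the Taft, Radford and book algebras, by
finding the graded comodule algebras and then computing their liftings.
The method was later applied to quantum linear spaces \cite{M2} and to
pointed Hopf algebras over $\mathbb S_3$ and $\mathbb S_4$ \cite{GM}.
The case of $u_q(\mathfrak{sl}_2)$ was revisited in \cite{NSS}. All of
these Hopf algebras are finite-dimensional.

\medbreak

The problem makes sense for every pointed Hopf algebra, see \cite{N},
and it still amounts to classifying exact module categories, now over
the category of comodules. The basic example is the Drinfeld--Jimbo
algebra $U_q(\g)$. Several classes of right simple comodule algebras
over it have been studied separately: Galois objects \cite{Ma}, coideal
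subalgebras containing all group-like elements \cite{HS1}, \cite{HK2},
coideal subalgebras of the Borel part \cite{HK1}, and quantum symmetric
pairs \cite{L}. The goal of this paper is to classify all of them at once.

\medbreak

Our main result, Theorem \ref{main}, concerns $H=\nic(V)\#\ku\Gamma$,
where $\Gamma$ is any group and $V$ is a sum of one-dimensional
Yetter--Drinfeld modules with finite root system and nontrivial
self-braidings. It gives a bijection between the comodule algebras in
question and pairs formed by a Weyl chamber and an algebra that is
\emph{injective} as a comodule over the reflected Hopf algebra, subject
to a positivity condition. Such algebras generalize Galois objects. They
are found by deforming the relations of a Nichols algebra, so no
coideal subalgebra has to be presented or lifted.

\medbreak

For $U_q(\g)$, with $q$ not a root of unity, the answer is the following
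(Theorem \ref{Uq}). A subgroup $F$ of the root lattice and an
alternating bicharacter $b$ on $F$ determine an isometry $\tau$ between
two sublattices of the root lattice. Indecomposable exact module
categories correspond to tuples $(F,b,w,w',c)$. Here $w,w'$ belong to the
Weyl group, and $c$ consists of one scalar for each positive root
$\alpha$ such that $w^{-1}\alpha$ and $w'^{-1}\tau(\alpha)$ are simple,
taken up to an explicit rescaling. There is a similar list for every
pointed Hopf domain of finite Gelfand--Kirillov dimension with finitely
generated abelian group and generic braiding. Mombelli's list for
$u_q(\mathfrak{sl}_2)$ is the case of Theorem \ref{main} with four
chambers.

\medbreak

The paper is arranged in this way. Section \ref{prelim} recalls
reflections of Nichols algebras. Section \ref{modcat} relates module
categories to comodule algebras in arbitrary dimension. In Section
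\ref{refl} we define reflections of comodule algebras. They extend the
reflections of graded coideal subalgebras introduced by Heckenberger and
Schneider \cite{HS1}, and are close in spirit to the partial
dualization of \cite{BLS}.

Section \ref{filt} replaces the Loewy filtration used in \cite{M1} by
filtrations that can be carried through reflections. These need not be
bounded below. The main theorem is proved in Section \ref{red}, and the
explicit lists are derived in Section \ref{class}.

\section{Preliminaries and notation}\label{prelim}

The field $\ku$ is algebraically closed of characteristic zero. Let $H$
be a pointed Hopf algebra with group of group-like elements $\Gamma$.
Comodules are left comodules of any dimension, with coaction $\lambda$,
and $\ca_H$ is the tensor category of the finite-dimensional ones. The
socle of a comodule $M$ is $M_0=\lambda^{-1}(\ku\Gamma\ot M)$. A colinear
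map is injective as soon as it is injective on the socle.

A comodule algebra is \emph{right $H$-simple} if it is nonzero and has
no costable right ideals other than zero and itself. For a subgroup
$F\subseteq\Gamma$ and a normalized cocycle $\psi\in Z^2(F,\ku^\times)$,
we write $\kF$ for the comodule algebra with basis $(e_f)_{f\in F}$, where
$e_fe_{f'}=\psi(f,f')e_{ff'}$ and $\lambda(e_f)=f\ot e_f$.

\subsection{Nichols algebras and chambers}\label{chambers}

Fix a group $\Gamma$, a lattice $L$ of finite rank, and homomorphisms
$\beta\mapsto g_\beta$ from $L$ to the center of $\Gamma$ and
$\beta\mapsto\chi_\beta$ from $L$ to $\Hom(\Gamma,\ku^\times)$. Put
$q(\beta,\gamma)=\chi_\gamma(g_\beta)$.

A basis $\Pi$ of $L$ defines a Yetter--Drinfeld module $V_\Pi$ with basis
$(x_\alpha)_{\alpha\in\Pi}$, its Nichols algebra $\nic_\Pi$, and the Hopf
algebra $H_\Pi=\nic_\Pi\#\ku\Gamma$, in which
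$$\Delta(x_\alpha)=x_\alpha\ot1+g_\alpha\ot x_\alpha,\qquad
gx_\alpha=\chi_\alpha(g)\,x_\alpha g\quad(g\in\Gamma).$$
We say \emph{weight} for gradings by $L$ and \emph{degree} for gradings by
$\Gamma$. Thus $x_\alpha$ has weight $\alpha$ and degree $g_\alpha$.

Let $\Delta_+(\Pi)\subseteq\mathbb N_0\Pi$ be the set of weights of the PBW
generators of $\nic_\Pi$ \cite{Kh}. We fix a basis $\Pi_0$ and assume that
\begin{equation}\label{hyp}
\Delta_+:=\Delta_+(\Pi_0)\text{ is finite, and }q(\beta,\beta)\neq1
\text{ for all }\beta\in\Delta_+ .
\end{equation}
Let $N_\beta\in\{2,3,\dots,\infty\}$ be the order of $q(\beta,\beta)$, and
put $h_\beta=\sum_{0\le l<N_\beta}X^{l\beta}$.

The following facts are proved in \cite{H}; see also \cite[Ch. 15]{HS2}.
They hold for $\Pi=\Pi_0$ and for every basis obtained from it by
iterating the operations $s_\alpha$ below. We call these bases
\emph{chambers}. For $\alpha\ne\gamma$ in $\Pi$ there is a largest integer
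$m=m_{\alpha\gamma}$ with $(\ad x_\alpha)^m x_\gamma\neq0$. The basis
$$s_\alpha\Pi=\{-\alpha\}\cup\{\gamma+m_{\alpha\gamma}\alpha:
\gamma\in\Pi,\ \gamma\ne\alpha\}$$
satisfies $s_{-\alpha}s_\alpha\Pi=\Pi$ and
$\Delta_+(s_\alpha\Pi)=(\Delta_+(\Pi)\setminus\{\alpha\})\cup\{-\alpha\}$.
The Hilbert series of $\nic_\Pi$ is $\prod_{\beta\in\Delta_+(\Pi)}h_\beta$.

\subsection{Coactions as skew derivations}

On a $\Gamma$-graded space, let $\sigma_\beta$ act by $\chi_\beta(g)$ in
degree $g$. Let $\Nn_\Pi$ be the Nichols algebra on generators
$\partial_\alpha$, $\alpha\in\Pi$, of weight $-\alpha$ and degree
$g_\alpha^{-1}$, with braiding
$\partial_\alpha\ot\partial_\gamma\mapsto
\sigma_\alpha(\partial_\gamma)\ot\partial_\alpha$.
It is the opposite of the graded dual of $\nic_\Pi$.

An \emph{$\Nn_\Pi$-module algebra} is a $\Gamma$-graded algebra with a
$\Gamma$-graded action of $\Nn_\Pi$ such that
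$$\partial_\alpha(ab)=\partial_\alpha(a)\,b+\sigma_\alpha(a)\,\partial_\alpha(b).$$
It is \emph{locally nilpotent} if each element is killed by all but
finitely many weight spaces of $\Nn_\Pi$. By duality, $H_\Pi$-comodule
algebras are the same as locally nilpotent $\Nn_\Pi$-module algebras. For
$a$ of degree $g$ the coaction is
\begin{equation}\label{coaction}
\lambda(a)=\sum\nolimits_j b_j\,g_{\beta_j}^{-1}g\ot u_j(a),
\end{equation}
where $(b_j)$, $(u_j)$ are dual bases of $\nic_\Pi$, $\Nn_\Pi$, of weights
$\beta_j$, $-\beta_j$. The socle is the common kernel of the
$\partial_\alpha$.

A module algebra $A$ has a smash product $A\#\Nn_\Pi$, which acts on $A$.
If $\sum u^{(1)}\ot u^{(2)}$ is the braided coproduct of $u\in\Nn_\Pi$, and
$-\beta$ denotes in each term the weight of $u^{(2)}$, then
\begin{equation}\label{smash}
u\,a=\sum u^{(1)}(\sigma_\beta a)\,u^{(2)} .
\end{equation}
Conversely, a $\Gamma$-graded algebra containing $\Nn_\Pi$ as a graded
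subalgebra is a module algebra under the \emph{adjoint action}
$\partial_\alpha(s)=\partial_\alpha s-\sigma_\alpha(s)\partial_\alpha$, and
\eqref{smash} holds in it.

\subsection{Reflections of Nichols algebras}\label{notation}

Fix a chamber $\Pi$ and $\alpha\in\Pi$. Put $\Pi'=s_\alpha\Pi$,
$N=N_\alpha$, $\Nn=\Nn_\Pi$ and $\Nn'=\Nn_{\Pi'}$, and write $\partial'$ for
the generators of $\Nn'$. Relations involving $N$-th powers are void when
$N=\infty$.

Let $\ku[y]$, with $y^N=0$, be the comodule subalgebra of $H_\Pi$ generated
by $y=x_\alpha$, and let $\Hc=\ku[y]\#\Nn$. Let $R\subseteq\Nn$ be the
subalgebra generated by the elements
$$d_{\gamma,l}=(\ad\partial_\alpha)^l\partial_\gamma,\qquad
\gamma\ne\alpha,\quad 0\le l\le m_{\alpha\gamma},$$
and let $R^+$ be its augmentation ideal. We have
$(\ad\partial_\alpha)d_{\gamma,m_{\alpha\gamma}}=0$. The next theorem is due
to Heckenberger \cite{H}. In this form part (3) is
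\cite[Thm. 3.12]{AHS}, and parts (1) and (2) are the standard
computations that precede it.

\begin{teo}\label{heck}
\begin{enumerate}
\item Multiplication $R\ot\ku[\partial_\alpha]\to\Nn$ is bijective, and
$$\Delta(d_{\gamma,l})\in d_{\gamma,l}\ot1+1\ot d_{\gamma,l}
+\sum\nolimits_{j<l}\ku\,\partial_\alpha^{\,l-j}\ot d_{\gamma,j}.$$
\item In $\Hc$, the element
$d_{\gamma,l}\,y-\sigma_{\gamma+l\alpha}(y)\,d_{\gamma,l}$ is zero if $l=0$,
and is a nonzero multiple of $d_{\gamma,l-1}$ if $l\geq1$.
\item The assignment $\partial'_{-\alpha}\mapsto y$,
$\partial'_{\gamma+m_{\alpha\gamma}\alpha}\mapsto d_{\gamma,m_{\alpha\gamma}}$
defines an algebra isomorphism from $\Nn'$ onto the subalgebra
$\ku[y]\ot R$ of $\Hc$.\qed
\end{enumerate}
\end{teo}

We identify $\Nn'$ with this subalgebra and write $\Delta'$ for its braided
coproduct. Suppose that $u\in\Nn'$ has weight $-\beta$ and
$\Delta'(u)\in1\ot u+\Nn'\ot\ku[y]$. Then $uy-\sigma_\beta(y)u$ has the same
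property, because $(1\ot u)(y\ot1)=\sigma_\beta(y)\ot u$. Descending from
$d_{\gamma,m_{\alpha\gamma}}$ by means of (2), we obtain for $\gamma\neq\alpha$
\begin{equation}\label{mirror}
\Delta'(\partial_\gamma)=1\ot\partial_\gamma+\sum\nolimits_l u_{\gamma,l}\ot y^l .
\end{equation}
Here $u_{\gamma,l}$ has weight $-\gamma-l\alpha$, so it lies in $\ku[y]R^+$.

\section{Exact module categories over categories of comodules}\label{modcat}

In this section $H$ is any pointed Hopf algebra. A module category $\Mo$
over $\ca_H$ is assumed to be abelian, with objects of finite length,
finite-dimensional Hom spaces and a biexact action. For $M,M'\in\Mo$ the
left exact functor $X\mapsto\Hom(X\ot M,M')$ is represented by a comodule
$\iHom(M,M')$, possibly of infinite dimension. We call $\Mo$ \emph{exact}
if $\iHom(M,-)$ is exact for every $M$. For finite categories this is
equivalent to the definition of \cite{EO}; see \cite[\S7.9]{EGNO}.

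The two statements below are known for finite-dimensional $H$ \cite{AM},
\cite{GM}, \cite{NSS}, and the freeness is proved in general in \cite{N}.
We check that the arguments need no finiteness.

\begin{lema}\label{socle}
A comodule algebra $A$ is right $H$-simple with trivial coinvariants if and
only if $A_0\simeq\kF$ for some $F$ and $\psi$. In this case the simple
objects of the category ${}^H\Mo_A$ of right $A$-modules in comodules are
the $\ku g\ot A$, $g\in\Gamma$, and every object is a free $A$-module.
\end{lema}

\begin{proof}
If $A_0=\kF$, a nonzero costable right ideal contains some unit $e_f$.
Conversely, let $A$ be right $H$-simple and $\lambda(a)=g\ot a\ne0$. The
image and the kernel of left multiplication by $a$ are costable right
ideals, so $a$ is invertible. If the coinvariants are trivial, it follows
that $A_0$ is a twisted group algebra.

A homogeneous element of the socle of a nonzero object gives an embedding
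of some simple object $\ku g\ot A$. By transfinite induction every object
has a filtration with such factors, so it is free.
\end{proof}

\begin{prop}\label{dictionary}
Equivalence classes of indecomposable exact module categories over $\ca_H$
are in bijection with the algebras of Lemma \ref{socle}, taken up to
isomorphism and up to conjugation $A\mapsto\ku g\ot A\ot\ku g^{-1}$. The
algebra $A$ corresponds to the category $\ca_A$ of finitely generated
objects of ${}^H\Mo_A$.
\end{prop}

\begin{proof}
Objects of $\ca_A$ are quotients of objects $X\ot A$ with $X\in\ca_H$. By
Lemma \ref{socle} they have finite length and finite-dimensional Hom
spaces, and $\ca_A$ is indecomposable. The space underlying $\iHom(M,M')$
is $\Hom_A(M,M')$. This is clear for $M=X\ot A$, and follows in general
from a presentation of $M$. Since $M$ is free, $\ca_A$ is exact.

Let $\Mo$ be exact and indecomposable. If $M,M'$ are simple objects in
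different $\Gamma$-orbits, then $\iHom(M',M)$ has zero socle, so it
vanishes. For an extension $0\to M\to E\to M'\to0$ we get
$\iHom(M',E)\simeq\iHom(M',M')$, and taking coinvariants shows that the
extension splits. Thus $\Mo$ decomposes according to the orbits of simple
objects, and there is only one orbit.

Fix a simple $M$ and put $A=\iHom(M,M)$. Its socle
$\bigoplus_g\Hom(\ku g\ot M,M)$ is a twisted group algebra. The exact
module functor $\Phi=\iHom(M,-)$ sends $\ku g\ot M$ to $\ku g\ot A$, so it
is faithful and lands in $\ca_A$. If $E'\subseteq E$ is the sum of the
images of all maps $X\ot M\to E$, then $\Phi(E')=\Phi(E)$, so $E'=E$.
Hence every object has a presentation by objects $X\ot M$. Since $\Phi$
identifies the morphisms $X\ot M\to E$ with the morphisms
$X\ot A\to\Phi(E)$, it is an equivalence.

Finally, $\ca_B\simeq\ca_A$ if and only if $B$ is the internal endomorphism
algebra of a simple object $\ku g\ot A$, that is,
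$B\simeq\ku g\ot A\ot\ku g^{-1}$.
\end{proof}

When $\dim H<\infty$, the same classes of algebras classify the
indecomposable exact module categories over $\Rep(H)$, through
$A\mapsto{}_A\Mo$ \cite{AM}, \cite{NSS}. This is the form used in \cite{M1}.

\section{Reflections of comodule algebras}\label{refl}

We return to the setting of \S\ref{chambers} and fix $F$ and $\psi$.

\begin{defi}
Let $\Pi$ be a chamber. A \emph{$\Pi$-algebra} is an $H_\Pi$-comodule
algebra $A$ with an identification $A_0=\kF$. Morphisms are the identity on
$\kF$, so they are injective.

An element $y\in A$ is \emph{$\alpha$-pure}, for $\alpha\in\Pi$, if
$\lambda(y)=x_\alpha\ot1+g_\alpha\ot y$. Equivalently, $y$ has degree
$g_\alpha$ and $\partial_\gamma(y)=\delta_{\alpha\gamma}$ for all
$\gamma\in\Pi$. It is \emph{normalized} if $e_fy=\chi_\alpha(f)\,ye_f$ for all
$f\in F$.
\end{defi}

\begin{lema}\label{normalized}
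If a $\Pi$-algebra has an $\alpha$-pure element, then it has exactly one
normalized $\alpha$-pure element.
\end{lema}

\begin{proof}
The group $F$ acts affinely on the set of $\alpha$-pure elements by
$f*y=\chi_\alpha(f)^{-1}e_fye_f^{-1}$. This set is a point if
$g_\alpha\notin F$. Otherwise it is a line $y+\ku e_{g_\alpha}$, on which
$g_\alpha$ acts with linear part $q(\alpha,\alpha)^{-1}\ne1$. So $g_\alpha$ has
a unique fixed point, and $F$ fixes it because $g_\alpha$ is central.
\end{proof}

We use the notation of \S\ref{notation}. For an $\Nn'$-module algebra $A'$,
let $A'[y]=\bigoplus_{0\le k<N}A'y^k$ be the subalgebra of $A'\#\Nn'$
generated by $A'$ and $y=\partial'_{-\alpha}$. Its product is determined by
\begin{equation}\label{r1}
y\,a=\partial'_{-\alpha}(a)+\sigma_\alpha^{-1}(a)\,y,\qquad a\in A'.
\end{equation}

\begin{lema}\label{raise}
The algebra $A'[y]$ is an $\Nn$-module algebra, with
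\begin{equation}\label{r2}
\begin{aligned}
\partial_\alpha(ay^k)&=(k)_{q(\alpha,\alpha)}\,\sigma_\alpha(a)\,y^{k-1},\\
\partial_\gamma(ay^k)&=\sum\nolimits_l u_{\gamma,l}(\sigma_\alpha^{-l}a)\,y^{k+l}
\qquad(\gamma\ne\alpha).
\end{aligned}
\end{equation}
The common kernel of these operators is $\{a\in A':R^+(a)=0\}$. If $A'$ is
locally nilpotent, so is $A'[y]$.
\end{lema}

\begin{proof}
The adjoint action of $\partial_\alpha$ on $\Hc$ restricts to a
$\sigma_\alpha$-derivation $\rho$ of $\Nn'$. It sends $y$ to $1$ and the other
generators to $0$. By Theorem \ref{heck}, $\Hc$ is the Ore extension
$\Nn'[\partial_\alpha;\sigma_\alpha,\rho]$ modulo $\partial_\alpha^N$.

Extend $\rho$ to $A'\#\Nn'$ by $\rho(A')=0$. This respects the relations of
the smash product: both sides of \eqref{r1} are sent to $a$, and for the
other generators both sides are sent to $0$. If $N<\infty$ we still have
$\rho^N=0$, so $\partial_\alpha^N$ is a normal element of the Ore extension.
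We obtain an algebra
$$\Ss(A')=(A'\#\Nn')[\partial_\alpha;\sigma_\alpha,\rho]/(\partial_\alpha^N)
=A'\ot\Hc .$$
It contains $\Nn$, which therefore acts on it by the adjoint action. We have
$\partial_\gamma(y)=\delta_{\alpha\gamma}$ and $\partial_\alpha(A')=0$. Applying
\eqref{smash} in $A'\#\Nn'$ to \eqref{mirror} gives \eqref{r2}. In
particular $A'[y]$ is stable.

The kernel of $\partial_\alpha$ on $A'[y]$ is $A'$. If $a\in A'$ and
$R^+(a)=0$, then every $\partial_\gamma$ kills $a$, because
$u_{\gamma,l}\in\ku[y]R^+$. Conversely, suppose that every $\partial_\gamma$
kills $a$. Then $\partial_\gamma a=\sigma_\gamma(a)\partial_\gamma$ in $\Ss(A')$
for all $\gamma\in\Pi$, and so
$d_{\gamma,l}\,a=\sigma_{\gamma+l\alpha}(a)\,d_{\gamma,l}$. This is an identity
in $A'\#\Nn'$. Applying it to $1\in A'$ gives $R^+(a)=0$.

Finally, let $v\in\Nn$ have weight $-\beta$, with $\beta\in\mathbb N_0\Pi$. By
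\eqref{r2}, $v(ay^k)$ is a combination of elements $u(a)y^l$, where
$u\in\Nn'$ has weight $\mu=(k-l)\alpha-\beta$. If $A'$ is locally nilpotent,
only finitely many $\mu$ contribute. For each of them
$\beta=(k-l)\alpha-\mu$ lies in $\mathbb N_0\Pi$ for only finitely many
$l\geq0$.
\end{proof}

\begin{prop}\label{reflection}
Let $A'$ be a $\Pi'$-algebra. Then $A'[y]$ is a $\Pi$-algebra if and only if
$A'$ has no $(-\alpha)$-pure element. The functor $A'\mapsto A'[y]$ is an
equivalence from the category of such $\Pi'$-algebras to the category of
$\Pi$-algebras having a normalized $\alpha$-pure element $y$ with $y^N=0$.
Its inverse is $A\mapsto\ker\partial_\alpha$.
\end{prop}

\begin{proof}
The space $J=\ku[y]R^+$ is the ideal of $\Nn'$ generated by the
$\partial'_\gamma$ with $\gamma\ne-\alpha$. By Lemma \ref{raise}, the socle of
$A'[y]$ consists of the elements of $A'$ killed by $J$. A $(-\alpha)$-pure
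element is such an element and is not in $\kF$. Conversely, let
$a\notin\kF$ be homogeneous and killed by $J$. Take $k\ge1$ maximal with
$(\partial'_{-\alpha})^k a\neq0$. This last element is a unit $e$ of $\kF$,
and $((\partial'_{-\alpha})^{k-1}a)\,e^{-1}$ is $(-\alpha)$-pure. This proves
the first assertion.

By \eqref{r1} and \eqref{r2}, $y$ is the normalized $\alpha$-pure element of
$A=A'[y]$. We can recover the action on $A'=\ker\partial_\alpha$ from $A$. The
operator $\partial'_{-\alpha}$ is given by \eqref{r1}. For
$d=d_{\gamma,m_{\alpha\gamma}}$ and $a\in A'$, formula \eqref{smash} and
Theorem \ref{heck} (1) give
\begin{equation}\label{r3}
d\,a-\sigma_{\gamma+m_{\alpha\gamma}\alpha}(a)\,d=d(a),
\end{equation}
where the right side uses the action of $\Nn$ on $A$. The left side is
$\partial'_{\gamma+m_{\alpha\gamma}\alpha}(a)$. Morphisms preserve $y$ by Lemma
\ref{normalized}, so the functor is fully faithful.

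\medbreak

Now let $A$ be any $\Pi$-algebra with a normalized $\alpha$-pure element $y$
such that $y^N=0$, and put $A'=\ker\partial_\alpha$. The operator
$\partial_\alpha$ is locally nilpotent, $\partial_\alpha^N=0$, and the first
formula of \eqref{r2} holds. Hence $A=\bigoplus_{k<N}A'y^k$.

The algebra $A\#\Nn$ contains $\Hc$, so $\Nn'$ acts on it by the adjoint
action. This action preserves $A'$. Indeed, $\partial_\alpha$ kills
$ya-\sigma_\alpha^{-1}(a)y$ for $a\in A'$. It also kills the element
\eqref{r3}, because $\partial_\alpha d$ is a multiple of $d\,\partial_\alpha$.
So $A'$ is an $\Nn'$-module algebra. Multiplication is an algebra
isomorphism $\Ss(A')\to A\#\Nn$, and it identifies $A'[y]$ with $A$ as
$\Nn$-module algebras. By Lemma \ref{raise},
\begin{equation}\label{r4}
\{a\in A':R^+(a)=0\}=\kF .
\end{equation}
Moreover $\partial'_{-\alpha}$ kills $\kF$, since $y$ is normalized.

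It remains to prove that $A'$ is locally nilpotent. Let $u\in R$ and
$a\in A'$, and let $b$ be the result of applying $u$ to $a$ in the
$\Nn$-module $A$. Since $\Delta(R)\subseteq\Nn\ot R$, we have $ua\in b+AR^+$
inside $A'\#\Nn'$. Applying this to $1\in A'$, we see that the result of
applying $u$ to $a$ in the $\Nn'$-module $A'$ is the constant term of
$b\in A'[y]$. So $R$ acts locally nilpotently on $A'$.

We show that a power of $\partial'_{-\alpha}$ kills $a$, by induction on the
least $n$ with $(R^+)^n(a)=0$. By Theorem \ref{heck} (2), $d_{\gamma,l}\,y^k$
is a combination of the $y^{k-j}d_{\gamma,l-j}$ with $j\le l$. The inductive
hypothesis applies to the elements $d_{\gamma,l-j}(a)$. Hence $R^+$ kills
$(\partial'_{-\alpha})^ka$ for large $k$, and \eqref{r4} gives
$(\partial'_{-\alpha})^{k+1}a=0$. As $\Nn'=R\,\ku[y]$, we conclude that $A'$ is
locally nilpotent. Its socle is $\kF$ by \eqref{r4}.
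\end{proof}

\section{Graded comodule algebras and order functions}\label{filt}

A $\Pi$-algebra $G$ is \emph{graded} if it has an algebra grading by weights,
compatible with degrees, for which $\kF$ has weight $0$ and $\partial_\alpha$
has weight $-\alpha$. Put $h(G)=\sum_\beta n_\beta X^\beta$, where $n_\beta$ is
the dimension of the component of weight $\beta$ and degree $g_\beta$. The next
lemma is a multigraded analogue of the results of \cite[\S7]{M1}.

\begin{lema}\label{graded}
A graded $\Pi$-algebra $G$ is isomorphic to $K\#\kF$, where
$K\subseteq\nic_\Pi$ is a weight-graded left coideal subalgebra with Hilbert
series $h(G)$. It has an $\alpha$-pure element if and only if $x_\alpha\in K$.
\end{lema}

\begin{proof}
Every nonzero homogeneous element is sent by some monomial in the
$\partial_\alpha$ to a nonzero element of the socle. So all weights lie in
$\mathbb N_0\Pi$, the component of weight $0$ is $\kF$, and the projection
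$p:G\to\kF$ is an algebra map. Then $(\mathrm{id}\ot p)\lambda$ is a morphism
from $G$ to the span of the elements $bf\ot e_f$, $b\in\nic_\Pi$, which is
$\nic_\Pi\#\kF$. It is injective and preserves weights and degrees. So its
image is $K\#\kF$, where $K_\beta$ is the image of the component of weight
$\beta$ and degree $g_\beta$. For the last assertion, note that the component
of weight $\alpha$ of an $\alpha$-pure element is $\alpha$-pure.
\end{proof}

From now on we fix an injective homomorphism $\eta:L\to\mathbb R$ that is
positive on $\Pi_0$. It takes some negative value on every other chamber.

\begin{defi}
Let $A$ be an $H_\Pi$-comodule algebra containing $\kF$. An \emph{order
function} is a map $\nu:A\to\mathbb R\cup\{-\infty\}$, equal to $-\infty$
exactly at $0$, such that the sets $A_{\le t}=\{\nu\le t\}$ are
$\Gamma$-graded subspaces and
$$\nu(e_f)=0,\qquad\nu(ab)\le\nu(a)+\nu(b),\qquad
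\nu(\partial_\alpha a)\le\nu(a)-\eta(\alpha).$$
Then $\gr A=\bigoplus_tA_{\le t}/A_{<t}$ is a comodule algebra. The class of
$a$ in $A_{\le\nu(a)}/A_{<\nu(a)}$ is its \emph{symbol}. We call $\nu$
\emph{good} if the socle of $\gr A$ is $\kF$.
\end{defi}

If $\nu$ is good, the first sentence of the last proof shows that its finite
values lie in $\eta(\mathbb N_0\Pi)$. Since $\eta$ is injective, $\gr A$ is then
a graded $\Pi$-algebra.

\begin{lema}\label{good}
\begin{enumerate}
\item If $A$ has a good order function, then $A_0=\kF$.
\item A $\Pi_0$-algebra has exactly one good order function.
\item If $\nu$ is good and $y$ is a normalized $\alpha$-pure element, then
$\nu(y)=\eta(\alpha)$.
\end{enumerate}
\end{lema}

\begin{proof}
(1). The symbol of a nonzero $a\in A_0$ lies in $\kF$, so $\nu(a)=0$.
Subtracting it leaves an element of $A_0$ of negative order, which must be
zero.

(2). Let $\nu_0(a)$ be the largest $\eta(\beta)$ such that $a$ is not killed by
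the component of $\Nn_{\Pi_0}$ of weight $-\beta$. This is an order function.
If $\nu_0(a)=0$, then $a\in A_0$. If $\nu_0(a)>0$, then
$\nu_0(\partial_\alpha a)=\nu_0(a)-\eta(\alpha)$ for some $\alpha$. So $\nu_0$ is
good. Any good $\nu$ is nonnegative on nonzero elements, which gives
$\nu\ge\nu_0$. A symbol of weight $\beta$ is not killed by the component of
weight $-\beta$, which gives $\nu\le\nu_0$.

(3). Every $\alpha$-pure element has order at least $\eta(\alpha)$, and if the
inequality is strict its symbol lies in the socle. Suppose this happens for
$y$. Then $y'=y-ce_{g_\alpha}$ has negative order for some $c\neq0$. It is
$\alpha$-pure and its symbol is not in the socle, so $\nu(y')=\eta(\alpha)$.
But $y$ is an affine combination of $y'$ and $g_\alpha*y'$, so
$\nu(y)\le\eta(\alpha)$, a contradiction.
\end{proof}

\begin{lema}\label{transport}
Keep the notation of Section \ref{refl}.
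\begin{enumerate}
\item Let $A'$ be a $\Pi'$-algebra with a good order function such that
$\gr A'$ has no $(-\alpha)$-pure element. Then $A'[y]$ is a $\Pi$-algebra,
\begin{equation}\label{nu}
\nu\Big(\sum a_ky^k\Big)=\max_k\big(\nu(a_k)+k\,\eta(\alpha)\big)
\end{equation}
is a good order function on it, and $\gr(A'[y])=(\gr A')[y]$.
\item Let $A=A'[y]$ be as in Proposition \ref{reflection}. Every good order
function on $A$ arises as in (1) from its restriction to $A'$.
\end{enumerate}
\end{lema}

\begin{proof}
(1). Formulas \eqref{r1} and \eqref{r2} are homogeneous in the weight. So
\eqref{nu} is an order function with associated graded algebra $(\gr A')[y]$.
Now apply Proposition \ref{reflection} to $\gr A'$, and then Lemma
\ref{good} (1).

(2). By Lemma \ref{good} (3), the symbol $\bar y$ is a normalized $\alpha$-pure
element of $\gr A$ with $\bar y^N=0$. Hence $\gr A=G'[\bar y]$, where
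$G'=\ker\partial_\alpha$ is a $\Pi'$-algebra without $(-\alpha)$-pure elements.
Symbols of elements of $A'$ lie in $G'$, so there is no cancellation between
the terms of $\sum a_ky^k$. This proves \eqref{nu} and $\gr A'=G'$. By
\eqref{r1} and \eqref{r3}, the restriction of $\nu$ is an order function on
$A'$, and the induced action of $\Nn'$ on $\gr A'$ is that of $G'$.
\end{proof}

The subcomodule $\nic_\Pi F=\bigoplus_{f\in F}\nic_\Pi f$ of $H_\Pi$ is
injective, with socle $\ku F$. We define the order of one of its elements as
the largest value of $\eta$ on the weights that occur in it.

\begin{lema}\label{form}
Let $A$ have a good order function. Let $\pi:A\to\ku$ be a linear form with
$\pi(e_f)=1$ that vanishes on $A_{<0}$ and in all degrees outside $F$. Then
$\varphi=(\mathrm{id}\ot\pi)\lambda$ is an injective colinear map
$A\to\nic_\Pi F$ that preserves orders.
\end{lema}

\begin{proof}
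By \eqref{coaction}, $\varphi$ takes values in $\nic_\Pi F$ and does not raise
orders. The map $\gr\varphi$ is colinear and sends $e_f$ to $f$, so it is
injective.
\end{proof}

Such a form always exists, because $\kF\cap A_{<0}=0$.

\section{Reduction to injective comodule algebras}\label{red}

\begin{defi}
Let $C$ be a chamber. A $C$-algebra is \emph{full} if it is injective as a
comodule. A full algebra is \emph{positive} if it admits a good order
function.
\end{defi}

The module category of a full algebra $E$ is semisimple, since extensions of
$\ku g\ot E$ by $\ku g'\ot E$ in ${}^{H_C}\Mo_E$ split. For $F=\Gamma$ the full
algebras are the Galois objects of $H_C$.

\subsection{Galleries}

A \emph{gallery} is a sequence of chambers $\Pi_0,\Pi_1,\dots,\Pi_n=C$ with
$\Pi_k=s_{\beta_k}\Pi_{k-1}$, where $\beta_k\in\Pi_{k-1}$ and $\eta(\beta_k)>0$.
The $\beta_k$ are then the distinct elements of $\Delta_+\setminus\Delta_+(C)$,
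and
\begin{equation}\label{roots}
\Delta_+(C)\setminus\{-\beta_{k+1},\dots,-\beta_n\}=\Delta_+(C)\cap\Delta_+(\Pi_k).
\end{equation}

Every chamber $C$ is the end of a \emph{standard gallery}. In it, $\beta_k$ is
the element of $\Pi_{k-1}\setminus\Delta_+(C)$ on which $\eta$ is smallest.
Indeed, each step removes $\beta_k$ from the set
$\Delta_+(\Pi_{k-1})\setminus\Delta_+(C)$, which therefore stays inside
$\Delta_+$, and the process stops only at $C$.

Along a gallery we apply Proposition \ref{reflection} with $\Pi'=\Pi_{k-1}$ and
$\alpha=-\beta_k$, and we call the new variable $y_k$. Consider first the graded
$\Pi_0$-algebra $\kF$. All weights of $\kF[y_1]\cdots[y_{k-1}]$ satisfy
$\eta\le0$, so this algebra has no $\beta_k$-pure element and the next step is
allowed. By Lemma \ref{graded},
\begin{equation}\label{P}
\kF[y_1]\cdots[y_n]=P\#\kF .
\end{equation}
Here $P$ is a graded left coideal subalgebra of $\nic_C$, with basis the
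monomials $y_1^{l_1}\cdots y_n^{l_n}$, $l_k<N_{\beta_k}$. Its Hilbert series is
$\prod_kh_{-\beta_k}$, and $\eta$ is negative on the weights of $P^+$.

\subsection{The correspondence}

\begin{lema}\label{chain}
Let $A^k=A^{k-1}[y_k]$, $1\le k\le n$, be obtained along a gallery by Lemma
\ref{transport} (1), and suppose that $\gr A^n=\nic_C\#\kF$. Then:
\begin{enumerate}
\item $h(\gr A^k)=\prod_{\beta\in\Delta_+(C)\cap\Delta_+(\Pi_k)}h_\beta$.
\item For $\beta\in\Pi_k$, the algebra $\gr A^k$ has a $\beta$-pure element if and
only if $\beta\in\Delta_+(C)$.
\item $A^n$ is full.
\end{enumerate}
\end{lema}

\begin{proof}
We have $h(\gr A^n)=h(\gr A^k)\prod_{l>k}h_{-\beta_l}$ in the ring of power
series supported on $\mathbb N_0C$. So (1) follows from \eqref{roots}. Part (2)
follows from (1) and Lemma \ref{graded}.

Part (3) needs an argument, because the order function of $A^n$ may be
unbounded below. By functoriality $A^n$ contains \eqref{P}, and multiplication
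$A^0\ot P\to A^n$ is bijective. Choose a form $\pi_0$ on $A^0$ as in Lemma
\ref{form}, and put $\pi(ap)=\pi_0(a)\varepsilon(p)$. Orders in $A^0$ are
nonnegative, so by \eqref{nu} the form $\pi$ vanishes on $A^n_{<0}$. Thus Lemma
\ref{form} applies to $\pi$. The resulting map $\varphi:A^n\to\nic_CF$ is right
$P$-linear. The map $\gr\varphi$ is bijective, since its source and target have
the same finite dimension in each weight and degree.

By Lemma \ref{socle}, $\nic_C$ is a free right $P$-module. As $P$ is connected,
it is free as a graded module. Hence $\nic_C/\nic_CP^+$ has Hilbert series
$\prod_{\beta\in\Delta_+(C)\cap\Delta_+}h_\beta$. In particular the weights of
$\nic_CF/(\nic_CF)P^+$ lie in $\mathbb N_0\Pi_0$, a set that is well ordered by
$\eta$.

We claim that each homogeneous $b\in\nic_CF$ lies in $\varphi(A^n)+(\nic_CF)P^+$.
This is clear if the weight of $b$ is not in $\mathbb N_0\Pi_0$. Otherwise, $b$
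differs from an element of $\varphi(A^n)$ by terms of smaller order, and the
claim follows by induction on this well-ordered set.

So the cokernel $M$ of $\varphi$ satisfies $M=MP^+$. It is an object of
${}^{H_C}\Mo_P$, hence free over $P$ by Lemma \ref{socle}. Therefore $M=0$ and
$A^n\simeq\nic_CF$ is injective.
\end{proof}

\begin{lema}\label{undeformed}
Let $E$ be a full $C$-algebra with a good order function. Then
$\gr E=\nic_C\#\kF$. For every gallery ending at $C$ there is a morphism of
$C$-algebras $P\#\kF\to E$.
\end{lema}

\begin{proof}
Take $\pi$ and $\varphi$ as in Lemma \ref{form}. The image of $\varphi$ is a direct
summand of $\nic_CF$ containing the socle. So $\varphi$ is bijective. It preserves
orders, and the first assertion follows from Lemma \ref{graded}.

Let $\iota:P\to E$ be the restriction of $\varphi^{-1}$. Then $\iota(1)=1$ and
$\iota(P^+)\subseteq E_{<0}$. Since $\varphi$ is injective, two colinear maps into
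$E$ coincide if they agree after composition with $\pi$. The colinear maps
$$p\ot p'\mapsto\iota(p)\iota(p'),\qquad p\ot p'\mapsto\iota(pp')$$
both give $\varepsilon\ot\varepsilon$, because $\pi$ vanishes on $E_{<0}$. So
$\iota$ is multiplicative. In the same way, for $f\in F$ the colinear map
$p\mapsto e_f\,\iota(f^{-1}pf)\,e_f^{-1}$ equals $\iota$. Hence $\iota$ extends to
$P\#\kF$.
\end{proof}

\begin{teo}\label{main}
Assume \eqref{hyp}, and fix $F$, $\psi$ and $\eta$. There is a bijection between
\begin{itemize}
\item[(i)] isomorphism classes of $\Pi_0$-algebras $A$, and
\item[(ii)] pairs $(C,E)$, where $C$ is a chamber and $E$ is an isomorphism class
of positive full $C$-algebras.
\end{itemize}
It is given by $E=A[y_1]\cdots[y_n]$ along the standard gallery of $C$, and
$$h(\gr A)=\prod\nolimits_{\beta\in\Delta_+\cap\Delta_+(C)}h_\beta .$$
\end{teo}

\begin{proof}
Give $A^0=A$ its unique good order function. Suppose that $A^0,\dots,A^{k-1}$
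have been constructed along a gallery. If $\gr A^{k-1}$ has a $\beta$-pure element
for every $\beta\in\Pi_{k-1}$, we stop. Otherwise, among the $\beta$ for which it
has none, let $\beta_k$ be the one with smallest $\eta$.

We have $\eta(\beta_k)>0$. If not, then $\beta_k=-\beta_l$ for some $l<k$. The
symbol of $y_l$ would be a nonzero element of $\gr A^{k-1}$ of weight $\beta_k$ and
degree $g_{\beta_k}$, contrary to Lemma \ref{graded}. So the gallery can be
extended, and Lemma \ref{transport} (1) gives $A^k=A^{k-1}[y_k]$.

After $n\le|\Delta_+|$ steps we stop at a chamber $C$. Since $\nic_C$ is generated
by $V_C$, Lemma \ref{graded} gives $\gr A^n=\nic_C\#\kF$. By Lemma \ref{chain},
$A^n$ is full and positive, and the gallery is the standard gallery of $C$. This
defines a map from (i) to (ii). It is injective, because $C$ determines the
gallery and each step is an equivalence by Proposition \ref{reflection}.

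Conversely, let $(C,E)$ be as in (ii). Choose a good order function on $E^n=E$ and
consider the standard gallery of $C$. We construct, by descending induction,
$\Pi_k$-algebras $E^k$ with good order functions that contain
$\kF[y_1]\cdots[y_k]$. For $k=n$ this is Lemma \ref{undeformed}. Given $E^k$, the
element $y_k$ is normalized and $(-\beta_k)$-pure, and $y_k^{N_{\beta_k}}=0$. By
Proposition \ref{reflection}, $E^k=E^{k-1}[y_k]$ for a $\Pi_{k-1}$-algebra
$E^{k-1}$ containing $\kF[y_1]\cdots[y_{k-1}]$. By Lemma \ref{transport} (2), the
order function comes from a good one on $E^{k-1}$.

Now Lemma \ref{chain} (2) shows that the procedure above, applied to $E^0$,
follows the standard gallery of $C$. Hence it returns $(C,E)$.
\end{proof}

\begin{rmk}\label{equivariance}
A character $t$ of $L$ acts on the algebras of every chamber by replacing
$\partial_\alpha$ with $t(\alpha)\partial_\alpha$. A character of $F$ acts by changing
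the identification of the socle with $\kF$. Since \eqref{r1} and \eqref{r2} are
homogeneous, the bijection commutes with both actions. If $\Gamma$ is abelian,
conjugation by $g\in\Gamma$ is the action of $t(\beta)=\chi_\beta(g)$.
\end{rmk}

\section{Some classification results}\label{class}

A relation of a Nichols algebra can be deformed only if its weight belongs to the
subgroup
$$\Lambda=\Lambda(F,\psi)=\{\beta\in L:\ g_\beta\in F,\quad
e_fe_{g_\beta}=\chi_\beta(f)\,e_{g_\beta}e_f\text{ for all }f\in F\}.$$
Taking $f=g_\beta$, we see that $q(\beta,\beta)=1$ for $\beta\in\Lambda$.

\subsection{Module categories for generic braidings}

Assume that no $q(\beta,\beta)$ with $\beta\in\Delta_+$ is a root of unity. Then each
chamber $C$ is of finite Cartan type. Let $C_1,\dots,C_s$ be the components of its
Dynkin diagram. We use three standard facts; see \cite{AA} and \cite[Ch. 16]{HS2}.
\begin{itemize}
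\item[(a)] $q(\alpha,\gamma)q(\gamma,\alpha)=1$ for $\alpha,\gamma$ in different
components.
\item[(b)] On $\mathbb ZC_j$ we have $q(\beta,\beta)=q_j^{\,Q_j(\beta)}$, where $q_j$ is
not a root of unity and $Q_j$ is a positive definite integral quadratic form. Hence
$\Lambda\cap\mathbb ZC_j=0$.
\item[(c)] $\nic_C$ is the quotient of $T(V_C)$ by the quantum Serre elements
$(\ad x_\alpha)^{1+m_{\alpha\gamma}}x_\gamma$, which are primitive.
\end{itemize}

A \emph{link} of $C$ is an element $\alpha+\gamma\in\Lambda$ with $\alpha,\gamma\in C$.
By (b), $\alpha$ and $\gamma$ lie in different components. Let $c=(c_\beta)$ be a family
of scalars indexed by the links. Put $z_\beta=c_\beta e_{g_\beta}$ if $\beta$ is a link,
and $z_\beta=0$ otherwise. Let $E(c)$ be generated by $\kF$ and elements $y_\alpha$,
$\alpha\in C$, subject to the Serre relations inside each component and to
\begin{equation}\label{rel}
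\begin{aligned}
e_fy_\alpha&=\chi_\alpha(f)\,y_\alpha e_f,\\
y_\alpha y_\gamma&=q(\alpha,\gamma)\,y_\gamma y_\alpha+z_{\alpha+\gamma}
\qquad(\alpha\in C_i,\ \gamma\in C_j,\ i>j).
\end{aligned}
\end{equation}
The coaction is $\lambda(y_\alpha)=x_\alpha\ot1+g_\alpha\ot y_\alpha$. For $F=\Gamma$, the
first assertion below is essentially due to Masuoka \cite{Ma}.

\begin{prop}\label{full}
The algebras $E(c)$ are full $C$-algebras, and every full $C$-algebra is isomorphic
to exactly one of them. The algebra $E(c)$ is positive if and only if $c_\beta=0$ for
all links $\beta$ with $\eta(\beta)<0$.
\end{prop}

\begin{proof}
Let $\widehat E$ be defined by \eqref{rel} alone, and apply the diamond lemma. The
ambiguities $e_fy_\alpha y_\gamma$ are resolvable by the definition of $\Lambda$. For
$\alpha,\gamma,\delta$ in three different components, (a) shows that the two reductions
of $y_\alpha y_\gamma y_\delta$ differ by a combination of
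$z_{\alpha+\gamma}y_\delta-q(\alpha+\gamma,\delta)\,y_\delta z_{\alpha+\gamma}$ and the two
analogous elements. These reduce to zero. Hence multiplication is a bijection
\begin{equation}\label{pbw}
T(V_{C_1})\ot\cdots\ot T(V_{C_s})\ot\kF\longrightarrow\widehat E .
\end{equation}
The same relations with $c=0$ and $\ku\Gamma$ in place of $\kF$ define a Hopf algebra
$\widehat H$. It coacts on $\widehat E$ and \eqref{pbw} is colinear. So $\widehat E$ is
isomorphic, as a comodule, to a direct summand of $\widehat H$, and its socle is $\kF$.

Let $r$ be a Serre element of $C_j$, of weight $\beta$, and let $\gamma\notin C_j$. By (a)
and (c), the element $ry_\gamma-q(\beta,\gamma)y_\gamma r$ lies in the socle of $\widehat E$.
By \eqref{rel}, it is a combination of nonempty words in the generators of $C_j$ with
coefficients in $\kF$. So it is zero. Consequently, factoring out the Serre elements
just replaces each $T(V_{C_j})$ in \eqref{pbw} by its Nichols algebra. Thus
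$E(c)\simeq\nic_CF$ as a comodule, and $E(c)$ is full.

Let $E$ be any full $C$-algebra. By injectivity, the unit $\ku\to E$ extends to the
subcomodule $\ku\oplus\ku x_\alpha$ of $H_C$. So $E$ has a normalized $\alpha$-pure element
$y_\alpha$ for every $\alpha\in C$. Evaluate a Serre element of weight $\beta$ at these
elements. By (c), the result is an element of the socle of degree $g_\beta$, and
conjugation by $e_f$ multiplies it by $\chi_\beta(f)$. Hence it vanishes unless
$\beta\in\Lambda$. By (b) we obtain a morphism $E(c)\to E$. It is bijective, because $E(c)$
is injective and has the same socle as $E$. The family $c$ is determined by $E$, by Lemma
\ref{normalized}.

Suppose that $c$ is supported on links with $\eta>0$. The order on $\nic_CF$ is then an
order function on $E(c)$ with $\gr E(c)=E(0)$, so $E(c)$ is positive. Conversely, let
$\nu$ be a good order function on $E(c)$. By Lemmas \ref{good} (3) and \ref{undeformed},
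the symbol of $y_\alpha$ is $x_\alpha\in\nic_C\#\kF$. So \eqref{rel} gives
$\nu(z_\beta)<\eta(\beta)$ for each link $\beta$. This means that $c_\beta=0$ or
$\eta(\beta)>0$.
\end{proof}

Combining this with Proposition \ref{dictionary}, Theorem \ref{main} and Remark
\ref{equivariance}, we obtain the following.

\begin{teo}\label{generic}
Assume that $\Gamma$ is abelian and that no $q(\beta,\beta)$ with $\beta\in\Delta_+$ is a root
of unity. Equivalence classes of indecomposable exact module categories over
$\ca_{H_{\Pi_0}}$ are in bijection with tuples $(F,[\psi],C,c)$. Here $F\subseteq\Gamma$ is a
subgroup, $[\psi]\in H^2(F,\ku^\times)$, $C$ is a chamber, and $c$ is a family of scalars
indexed by the links $\beta$ of $C$ with $\eta(\beta)>0$. The family $c$ is taken modulo
$$c_\beta\longmapsto\kappa(g_\beta)\,\chi_\beta(g)\,c_\beta,\qquad
\kappa\in\Hom(F,\ku^\times),\quad g\in\Gamma .$$
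\end{teo}

Let $U$ be a pointed Hopf algebra that is a domain of finite Gelfand--Kirillov dimension,
with finitely generated abelian group and generic infinitesimal braiding. By \cite{AA}, $U$
is obtained by linking from a Hopf algebra $H=H_{\Pi_0}$ as in Theorem \ref{generic}. It is
therefore a cocycle deformation of $H$ \cite{KS}, \cite{Ma}. Hence $\ca_U\simeq\ca_H$, and
Theorem \ref{generic} also gives the classification for $U$. The comodule algebras over $U$
are obtained by twisting the product with the cocycle, as in \cite[\S2.1]{M1}.

\subsection{Module categories for $U_q(\g)$}

Let $\g$ be a semisimple Lie algebra with root lattice $Q$, simple roots $\Sigma$ and Weyl
group $W$. Let $q\in\ku^\times$ not be a root of unity. The Hopf algebra $U_q(\g)$ has group
$\Gamma=\{K_\mu\}\simeq Q$ and skew-primitive generators $E_\alpha$ and $F_\alpha K_\alpha$,
$\alpha\in\Sigma$. It corresponds to the data
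$$L=Q\oplus Q,\qquad g_{(\mu,\mu')}=K_{\mu+\mu'},\qquad
\chi_{(\mu,\mu')}(K_\gamma)=q^{\langle\mu-\mu',\gamma\rangle},$$
where $\langle\,,\rangle$ is the invariant scalar product. The chambers are
$(w\Sigma,0)\cup(0,w'\Sigma)$ with $w,w'\in W$.

For $F\subseteq Q$, a class $[\psi]$ is the same as an alternating bicharacter
$b(f,f')=\psi(f,f')/\psi(f',f)$. We have
$$\Lambda=\{(\mu,\mu'):\ \mu+\mu'\in F,\quad
b(f,\mu+\mu')=q^{\langle\mu-\mu',f\rangle}\text{ for all }f\in F\}.$$
Taking $f=\mu+\mu'$ gives $\langle\mu,\mu\rangle=\langle\mu',\mu'\rangle$ on $\Lambda$. So
$\Lambda$ is the graph of an isometry $\tau=\tau_{F,b}$ between two sublattices of $Q$. Put
$$I(w,w')=\{\alpha\in w\Sigma:\ \alpha>0,\ \tau(\alpha)\text{ is defined and lies in }w'\Sigma\}.$$

\begin{teo}\label{Uq}
Equivalence classes of indecomposable exact module categories over $\ca_{U_q(\g)}$ are in
bijection with tuples $(F,b,w,w',c)$. Here $F\subseteq Q$ is a subgroup, $b$ is an alternating
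bicharacter on $F$, $w,w'\in W$, and $c\in\ku^{I(w,w')}$ is taken modulo
$$c_\alpha\longmapsto\kappa(\alpha+\tau\alpha)\,q^{\langle\alpha-\tau\alpha,\mu\rangle}\,c_\alpha,
\qquad\kappa\in\Hom(F,\ku^\times),\quad\mu\in Q .$$
The same tuples classify the right $U_q(\g)$-simple comodule algebras with trivial
coinvariants, up to isomorphism and conjugation.
\end{teo}

\begin{proof}
Choose $\eta$ so that $\eta(\alpha,0)>\eta(0,\alpha')>0$ for all positive roots $\alpha,\alpha'$.
The links of the chamber $(w,w')$ are the pairs $(\alpha,\tau\alpha)$ with $\alpha\in w\Sigma$ and
$\tau\alpha\in w'\Sigma$. Such a link has $\eta>0$ exactly when $\alpha>0$. Now apply Theorem
\ref{generic} and Proposition \ref{dictionary}.
\end{proof}

\begin{rmk}
Let $S=\{\alpha\in\Sigma: w\alpha\in I(w,w'),\ c_{w\alpha}\ne0\}$. Then $w'^{-1}\tau w$ is an
isometry from $S$ onto a subset $T$ of $\Sigma$. This is a generalized Belavin--Drinfeld triple.
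The same triples govern Karolinsky's classification of the Lagrangian subalgebras of
$\g\oplus\g$ \cite{Ka}, \cite{EL}, of which Theorem \ref{Uq} is a quantum counterpart.
\end{rmk}

The following consequence extends to the whole of $U_q(\g)$ the description by characters that
Heckenberger and Kolb \cite{HK1} gave for the Borel part.

\begin{cor}\label{coideal}
The left coideal subalgebras of $U_q(\g)$ whose intersection with $\ku\Gamma$ is a Hopf
subalgebra are exactly the algebras $(\mathrm{id}\ot\phi)\lambda(A)$. Here $A$ runs over the
comodule algebras of the tuples $(F,1,w,w',c)$, with all $c\in\ku^{I(w,w')}$, and $\phi$ runs
over the algebra maps $A\to\ku$. The coideal subalgebra determines $F$, $w$, $w'$ and the class
of $c$.
\end{cor}

\begin{proof}
The cocycle relating $U_q(\g)$ to its graded version is trivial on $\Gamma$, so it does not change
socles. A coideal subalgebra as in the statement has socle $\ku F$. It is therefore the image of
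a colinear algebra embedding $j:A\to U_q(\g)$ for some $A$ in the list, and
$j=(\mathrm{id}\ot\varepsilon j)\lambda$. Conversely, $(\mathrm{id}\ot\phi)\lambda$ is a colinear
algebra map that is injective on the socle. The last assertion follows from Theorem \ref{Uq}.
\end{proof}

\subsection{Module categories over $\Rep(u_q(\mathfrak{sl}_2))$}

We finish by recovering the theorem of \cite{M1}. Let $q$ have odd order $n>1$. Then
$u_q(\mathfrak{sl}_2)$ is a cocycle deformation of $H_{\Pi_0}$, where $\Gamma=\langle K\rangle$ has
order $n$, $\Pi_0=\{\alpha,\alpha'\}$, $g_\alpha=g_{\alpha'}=K$ and
$\chi_\alpha(K)=q^2=\chi_{\alpha'}(K)^{-1}$. We may take $\psi=1$. The group $\Lambda$ always
contains $n\alpha$ and $n\alpha'$. It contains $\alpha+\alpha'$ only if $F=\Gamma$, and
$\alpha-\alpha'$ only if $F=1$, and it does contain them in these cases.

In each of the four chambers $\{\gamma,\gamma'\}=\{\pm\alpha,\pm\alpha'\}$, the Nichols algebra is
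defined by three primitive relations. The proof of Proposition \ref{full} applies, since
$y_\gamma^n$ and $y_{\gamma'}^n$ are central in $\widehat E$. So the full algebras are given by
$$y_\gamma^n=\xi,\qquad y_{\gamma'}^n=\xi',\qquad
y_\gamma y_{\gamma'}-q(\gamma,\gamma')\,y_{\gamma'}y_\gamma=c\,e_{g_{\gamma+\gamma'}} .$$
In a positive full algebra, the parameters that may be nonzero are those whose relation has its
weight in $\Lambda$ and satisfies $\eta>0$. For $\eta(\alpha)>\eta(\alpha')>0$, Theorem \ref{main}
gives the following table.
$$\begin{array}{c|c|l}
C&\gr A\text{ is generated by }\ku F\text{ and}&\text{parameters}\\ \hline
\alpha,\ \alpha'&x_\alpha,\ x_{\alpha'}&\xi,\ \xi',\text{ and }c\text{ if }F=\Gamma\\
\alpha,\ -\alpha'&x_\alpha&\xi,\text{ and }c\text{ if }F=1\\
-\alpha,\ \alpha'&x_{\alpha'}&\xi'\\
-\alpha,\ -\alpha'&\text{nothing else}&\text{none}
\end{array}$$
By Remark \ref{equivariance}, the only identification between the resulting module categories is
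multiplication of $c$ by an $n$-th root of unity. These are the families of \cite{M1} and
\cite{NSS}.

\section{Some further comments}

1. Theorem \ref{main} also applies to Nichols algebras of super type. By \cite{AG}, it applies to
every finite-dimensional pointed Hopf algebra with abelian group as well. In these cases it reduces
the classification to that of full algebras. We have listed the full algebras only for generic
braidings and for $u_q(\mathfrak{sl}_2)$.

\medbreak

2. Corollary \ref{coideal} stops short of an explicit list of coideal subalgebras, because we have
not determined the algebra maps $A\to\ku$.

\medbreak

3. Two hypotheses are essential for our proof. Finiteness of the root system makes the galleries
terminate, so Kac--Moody algebras of infinite type are not covered. The decomposition of $V$ into
one-dimensional summands ensures that a graded comodule algebra contains each summand either
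entirely or not at all. This fails for the Fomin--Kirillov algebras, and we do not know what should
replace the chambers there.

\end{document}
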